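\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{qst}[thm]{Question}
\newtheorem*{introcor}{Theorem (Corollary~\ref{maincor})}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\ann}{Ann}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\tor}{Tor}
\DeclareMathOperator{\ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pf}{Pf}

\title{On the Regularity of Normal and Factorial Graded Domains}
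\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Eisenbud-Goto regularity conjecture fails for projectively normal varieties, and even for varieties with factorial coordinate ring. Over any field, no polynomial in the degree bounds the regularity of normal graded domains of codimension two, or of factorial ones of codimension three. This remains so under any fixed Serre condition $(S_m)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a standard graded polynomial ring over a field $k$. For a finitely generated graded $S$-module $M$, write
\begin{align*}
\beta_i(M) &= \dim_k \tor_i^S(M,k),\\
T_i(M) &= \sup\{j \mid \tor_i^S(M,k)_j \neq 0\}
\end{align*}
for the Betti numbers and the maximal graded shifts. The Castelnuovo-Mumford regularity is $\reg(M)=\max_i\{T_i(M)-i\}$. For a homogeneous ideal $I$, the largest degree of a minimal generator is $T_1(S/I)$, which is at most $\reg(S/I)+1$. We call a prime ideal \emph{nondegenerate} if it is homogeneous and contains no nonzero linear form. This paper concerns the following conjecture.

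\begin{conj}[Eisenbud-Goto \cite{EG}]\label{EGconj}
If $k$ is algebraically closed and $P\subset S$ is a nondegenerate prime, then
\[\reg(S/P)\le \deg(S/P)-\codim(P).\]
\end{conj}

The inequality holds when $S/P$ is Cohen-Macaulay \cite{EG}, for curves \cite{GLP}, and for smooth complex surfaces \cite{La}. In general it is false.

\begin{thm}[McCullough-Peeva \cite{MP}]\label{MPthm}
Over any field, the regularity of nondegenerate primes is not bounded by a polynomial function of the degree.
\end{thm}

Further counterexamples appear in \cite{CCMPV, Ch, M2}. A bound depending only on the degree does exist over algebraically closed fields \cite{CCMPV}, and an explicit one is given in \cite{CLM}. Theorem~\ref{MPthm} is proved with Rees-like algebras, and these are never normal \cite{MMM}. Attention has therefore turned to varieties with better singularities; see the survey \cite{MP2}. To our knowledge both parts of the next question have remained open.

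\begin{qst}\label{normalqst}
Does Conjecture~\ref{EGconj} hold when $S/P$ is normal, that is, for projectively normal varieties? Is their regularity at least bounded by a polynomial in the degree?
\end{qst}

We answer both parts in the negative. Neither unique factorization nor a stronger Serre condition changes the answer.

\begin{introcor}
Let $k$ be any field and let $m,c\ge 2$. There is a constant $C$ such that for every large $n$ there is a nondegenerate prime $P$ of codimension $c$ in a polynomial ring $S$ over $k$ with
\[\deg(S/P)\le Cn^{3m} \qquad\text{and}\qquad T_1(S/P)>2^n,\]
for which $S/P$ is normal and satisfies $(S_m)$ and $(R_3)$. If $c=2$, one may take $\deg(S/P)\le Cn^{2m}$. If $c\ge3$, one may take $S/P$ to be factorial and to satisfy $(R_6)$.
\end{introcor}

For instance, there are projectively normal varieties of codimension two and arbitrarily large degree $e$ whose ideals need a generator of degree at least $2^{\varepsilon e^{1/4}}$, for a fixed $\varepsilon>0$. Example~\ref{fixed} gives superlinear growth inside a fixed projective space.

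Our starting point is the method of McCullough \cite[Theorem 3.3]{M}. He regards $M$ as a module over a Cohen-Macaulay ring $S/J$ with $J\subseteq\ann(M)$, replaces $M$ by its successive syzygies over $S/J$, and keeps track of the maximal shifts over $S$. Each step gains one unit of depth at the price of one more shift of $M$. Continuing until the module is Cohen-Macaulay gives an upper bound on regularity. Normality asks for only a bounded amount of depth, so we stop after a bounded number of steps and use the same accounting for a lower bound.

The accounting enters twice. First, a partial resolution over a Cohen-Macaulay ring built from Segre products yields a module $M$ for which $T_m(M)$ and $\beta_m(M)$ are small while $T_{m+1}(M)$ is exponentially large. Late jumps in the maximal shifts are known from work of Ullery \cite{U}; here we also need the Betti number before the jump to be far smaller than the jump. Second, the $(m+1)$st syzygy of $M$ over $S$ has enough depth to produce a domain satisfying $(S_m)$. The degree of this domain is controlled by $T_m(M)$, $\beta_m(M)$ and $\ann(M)$, while its equations record $T_{m+1}(M)$.

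Section~\ref{prelim} constructs the module and studies its syzygy. In Section~\ref{mainresults} we construct the primes and give an example.

\section{Preliminary Results}\label{prelim}

The first lemma iterates the inequalities of \cite[Lemma 2.1]{M}.

\begin{lem}\label{shift}
Let $m\ge1$, and let $\cdots\to G_1\to G_0\to0$ be a complex of finitely generated graded $S$-modules with $H_p(G)=0$ for $0<p<m$. Set $M=H_0(G)$ and $\tau=\max_{p+q=m}T_q(G_p)$. Then
\begin{enumerate}
\item $T_m(M)\le\tau$ and $\beta_m(M)\le\sum_{p+q=m}\beta_q(G_p)$;
\item $T_0(H_m(G))\le\max\{\tau,\,T_{m+1}(M)\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $M_0=M$, $M_p=\im(G_p\to G_{p-1})$ for $1\le p\le m$, and $M_{m+1}=\Ker(G_m\to G_{m-1})$. The sequences $0\to M_{p+1}\to G_p\to M_p\to0$ are exact for $0\le p\le m$. With $q=m-p$, the long exact sequence of $\tor$ gives
\begin{align*}
T_q(M_p)&\le\max\{T_q(G_p),\,T_{q-1}(M_{p+1})\},\\
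\beta_q(M_p)&\le\beta_q(G_p)+\beta_{q-1}(M_{p+1}),\\
T_q(M_{p+1})&\le\max\{T_q(G_p),\,T_{q+1}(M_p)\}.
\end{align*}
The first two lines, for $p=0,\ldots,m$, prove (1). The third gives $T_0(M_{m+1})\le\max\{\tau,T_{m+1}(M)\}$. Since $H_m(G)$ is a quotient of $M_{m+1}$, (2) follows.
\end{proof}

Fix integers $n\ge1$ and $d\ge2$. Grade $B=k[x_0,y_0,\ldots,x_n,y_n]$ by $\N^{n+1}$, giving $x_j$ and $y_j$ the $j$th unit vector $\epsilon_j$. We refer to these multidegrees as \emph{weights}. Set
\[f_j=x_jy_{j-1}^d-y_jx_{j-1}^d\quad(1\le j\le n),\qquad \overline B=B/(f_1,\ldots,f_n).\]
We will study these binomials together with $x_n^4$ and $y_n^4$. They form an iterated version of Caviglia's ideal $(x^d,y^d,xz^{d-1}-yw^{d-1})$ \cite{Ca}. The substitution $x_j\mapsto x^{d^j}$, $y_j\mapsto y^{d^j}$ defines a homomorphism $\Phi:\overline B\to k[x,y]$. It sends weight $v$ to degree $\|v\|=\sum_j v_jd^j$.

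\begin{lem}\label{digits}
The sequence $f_1,\ldots,f_n$ is regular. If $v\in\N^{n+1}$ and $v_j\ge d$ for all $j<n$, then $\Phi:\overline B_v\to k[x,y]_{\|v\|}$ is bijective.
\end{lem}

\begin{proof}
In the lexicographic order with $x_n>\cdots>x_0>y_n>\cdots>y_0$, the leading terms $x_jy_{j-1}^d$ are pairwise coprime. Hence the $f_j$ form a regular sequence and a Gr\"obner basis. Thus $\overline B_v$ has as a basis the monomials $\prod_j x_j^{a_j}y_j^{v_j-a_j}$ with $0\le a_j\le v_j$ such that
\[a_j>0\ \Longrightarrow\ a_{j-1}>v_{j-1}-d\qquad(1\le j\le n).\]
Call such a sequence $(a_0,\ldots,a_n)$ admissible. Since $v_{j-1}\ge d$, an admissible sequence with $a_{j-1}=0$ has $a_j=0$.

We must show that $a\mapsto\|a\|$ is a bijection from the admissible sequences onto $\{0,\ldots,\|v\|\}$. This is clear for sequences of length one. By induction, admissible tails $(a_1,\ldots,a_n)$ correspond bijectively to the integers $t=\sum_{j\ge1}a_jd^{j-1}$ with $0\le t\le(\|v\|-v_0)/d$. Moreover, $t=0$ if and only if $a_1=0$. For $t=0$, the number $\|a\|=a_0+dt$ takes the values $0,\ldots,v_0$. For $t>0$, it takes the values $v_0+d(t-1)+1,\ldots,v_0+dt$. These intervals partition $\{0,\ldots,\|v\|\}$.
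\end{proof}

Let $K$ be the Koszul complex over $B$ on $f_1,\ldots,f_n,x_n^4,y_n^4$, and let $K_w$ be its strand of weight $w$. Set
\[\Lambda=\{w\in\N^{n+1}\mid w_j\le d\text{ for }1\le j<n,\text{ and }w_n\le4\}.\]
The coordinate $w_0$ is unrestricted. Finally put
\[b_n=4d^n-1-\sum_{j=2}^n d^j,\]
and note that $b_n\ge2d^n$.

\begin{prop}\label{strands}
Let $w\in\Lambda$. If $w=(b,d,\ldots,d,4)$ with $b>b_n$, then the homology of $K_w$ is nonzero and lies in homological degree $1$. Otherwise it lies in homological degree $0$.
\end{prop}

\begin{proof}
By Lemma~\ref{digits}, $K$ has the same homology as the Koszul complex on $x_n^4,y_n^4$ over $\overline B$. This settles the case $w_n<4$. Suppose $w_n=4$ and put $w'=w-4\epsilon_n$. Then $K_w$ has the homology of the two-term complex
\[\mu_w:\overline B_{w'}^{\,2}\longrightarrow\overline B_w,\qquad (g,h)\longmapsto gx_n^4+hy_n^4.\]

First let $w=(b,d,\ldots,d,4)$ with $b\ge d$. Lemma~\ref{digits} applies to both $w$ and $w'$, and identifies $\mu_w$ with
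\[(x^e,y^e):k[x,y]_u^2\longrightarrow k[x,y]_{u+e},\qquad e=4d^n,\quad u=\|w'\|=e-1+(b-b_n).\]
This map is injective if and only if $u\le e-1$, and surjective if and only if $u\ge e-1$. The assertion follows for these weights.

For any other $w$ with $w_n=4$, there is an index $1\le i\le n$ such that $w_{i-1}<d$ and $w_j=d$ for $i\le j<n$. No nonzero multiple of $f_i$ has weight $w$ or $w'$. So in these weights $\overline B$ agrees with
\[\frac{k[x_0,y_0,\ldots,x_{i-1},y_{i-1}]}{(f_1,\ldots,f_{i-1})}\otimes_k\frac{k[x_i,y_i,\ldots,x_n,y_n]}{(f_{i+1},\ldots,f_n)},\]
and $\mu_w=\mathrm{id}\otimes\mu'$, where $\mu'$ is the corresponding map for the second factor. If $i=n$, then $\mu'$ is injective because $x_n^4$ and $y_n^4$ are linearly independent. If $i<n$, then $\mu'$ is injective by the first case, applied with $n-i$ in place of $n$ and $b=d\le b_{n-i}$.
\end{proof}

Thus $H_0(K)$ and $H_1(K)$ never occur in the same weight of $\Lambda$. Taking tensor powers one weight at a time will move them apart without creating homology in between. This use of the K\"unneth formula is modeled on the constructions of Eisenbud and Schreyer on products of projective spaces \cite{ES}.

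\begin{prop}\label{module}
For each $m\ge2$ there is a constant $C_0$, depending only on $m$, with the following property. If $d^{n-1}\ge C_0$, then there is a module $M=S/I$ over a polynomial ring $S$ in $2^m(n+1)$ variables such that
\begin{enumerate}
\item $z^{d+3}M=0$ for $2^mn$ of the variables $z$;
\item $T_m(M)\le C_0d$ and $\beta_m(M)\le C_0n^md^{2m(m+1)}$;
\item $T_{m+1}(M)>2d^n$.
\end{enumerate}
\end{prop}

\begin{proof}
All tensor products in this proof are over $k$, and implied constants depend only on $m$. Let
\[R=\bigoplus_{w}B_w^{\otimes m}=R^{(0)}\otimes\cdots\otimes R^{(n)},\qquad R^{(j)}=\bigoplus_{t\ge0}k[x_j,y_j]_t^{\otimes m}.\]
Each $R^{(j)}$ is the Segre ring of $(\PP^1)^m$, and is a quotient of a polynomial ring $S^{(j)}$ in $2^m$ variables. Put $S=S^{(0)}\otimes\cdots\otimes S^{(n)}$. The standard grading assigns degree $\sum_jw_j$ to weight $w$.

The sum $\bigoplus_wK_w^{\otimes m}$ is a complex of $R$-modules. Since $\N^{n+1}\setminus\Lambda$ is stable under adding elements of $\N^{n+1}$, the summands with $w\notin\Lambda$ form a subcomplex of $R$-modules. Let
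\[G=\bigoplus_{w\in\Lambda}K_w^{\otimes m}\]
be the quotient, and set $M=H_0(G)$. This is a quotient of $R$. The variables of $S^{(1)},\ldots,S^{(n)}$ satisfy (1), since $w_j\le d+2$ for $w\in\Lambda$ and $j\ge1$. By Proposition~\ref{strands} and the K\"unneth formula, $H_p(G)=0$ for $p\ne0,m$, and $H_m(G)$ is nonzero and lives in degrees greater than $b_n$. In particular,
\begin{equation}\label{big}
T_0(H_m(G))>2d^n.
\end{equation}

We now estimate $\tor_q^S(G_p,k)$ for $p+q=m$. The module $G_p$ has one summand for each $m$-tuple of standard basis elements of $K$ whose homological degrees add up to $p$. There are $\binom{m(n+2)}{p}=O(n^p)$ such tuples. If the basis elements have weights $\alpha_1,\ldots,\alpha_m$, the summand is $N=N^{(0)}\otimes\cdots\otimes N^{(n)}$, where
\[N^{(j)}=\bigoplus_t\ \bigotimes_{i=1}^m k[x_j,y_j]_{t-\alpha_{ij}}\]
and $t$ runs over the values allowed for $w_j$ in $\Lambda$. The weight of each of the $n+2$ generators of $K$ has at most two nonzero coordinates. Hence, with at most $2p$ exceptions, $N^{(j)}$ is cyclic and generated in degree $0$.

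We claim that $\reg(N^{(j)})\le d+m$ over $S^{(j)}$. For $j\ge1$ the module vanishes in degrees above $d+2$. For $j=0$ we have $\alpha_{i0}\in\{0,d\}$ and
\[N^{(0)}=\bigoplus_{t\in\mathbb Z}H^0\big((\PP^1)^m,\mathcal O(t-\alpha_{10},\ldots,t-\alpha_{m0})\big).\]
These line bundles have no higher cohomology for $t\ge d-1$, so the claim follows from the description of regularity by local cohomology.

Also $N^{(j)}$ vanishes in negative degrees, and $\dim_kN^{(j)}_t\le(t+1)^m$ for $t\ge0$. Computing $\tor$ with the Koszul complex on the $2^m$ variables of $S^{(j)}$, we obtain
\[T_i(N^{(j)})=O(d),\qquad\beta_i(N^{(j)})\le\binom{2^m}{i}(d+m+1)^{m+1}=O(d^{m+1})\]
for all $i$. Now
\[\tor_q^S(N,k)=\bigoplus_{q_0+\cdots+q_n=q}\ \bigotimes_{j=0}^n\tor_{q_j}^{S^{(j)}}(N^{(j)},k).\]
There are $O(n^q)$ summands. In each of them, all but at most $2p+q\le2m$ of the factors equal $k$ in degree $0$. Therefore
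\[T_q(G_p)=O(d),\qquad\beta_q(G_p)=O\big(n^md^{2m(m+1)}\big).\]
For a suitable $C_0$, Lemma~\ref{shift}(1) gives (2), and the number $\tau$ in that lemma is at most $C_0d\le d^n$. Then (3) follows from \eqref{big} and Lemma~\ref{shift}(2).
\end{proof}

Next we pass to a syzygy module. As in \cite[Theorem 3.1]{M}, an element of the annihilator links two consecutive steps of the resolution. Write $(-)^*=\Hom_S(-,S)$.

\begin{lem}\label{syzygy}
Let $m\ge2$ and let $M=S/I$ be graded with $\pd(M)>m$. Suppose that $z_1^\rho,\ldots,z_\nu^\rho\in I$ for distinct variables $z_1,\ldots,z_\nu$, where $\nu\ge m+2$. Set $\q=(z_1,\ldots,z_\nu)$ and $a=T_m(M)+\rho$. Let $E$ be the direct sum of the $(m+1)$st syzygy module of $M$ and finitely many copies of $S$. Then:
\begin{enumerate}
\item if $\p\not\supseteq\q$ is a prime, then $E_\p$ is free and is generated by the elements of $E$ of degree $a$;
\item $\pd(E^*)\le m$, and $E^*$ is generated in degrees at most $0$;
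\item if $E$ has rank $r$, there is a homogeneous map $\det:\bigwedge^rE\to S$, lowering degrees by some $\delta\ge0$, which is an isomorphism wherever $E$ is locally free.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(F_\bullet,\partial)$ be the minimal free resolution of $M$. Statements (1) and (2) hold for the summands $S$, so in proving them we may assume $E=\Ker(F_m\to F_{m-1})$.

(1) Choose $z=z_i\notin\p$. Since $M_\p=0$, the module $E_\p$ is free. Multiplication by $z^\rho$ on $F_\bullet$ equals $\partial h+h\partial$ for a homotopy $h$ raising internal degrees by $\rho$. Hence $z^\rho E\subseteq\partial h(F_m)\subseteq E$. So $E_\p$ is generated by homogeneous elements of degree at most $a$. Multiplying them by powers of $z$ brings them to degree $a$.

(2) We have $\ext^i_S(M,S)=0$ for $i<\nu$, and in particular for $i\le m+1$. Since $E^*=\Ker(F_{m+1}^*\to F_{m+2}^*)$, the sequence $0\to F_0^*\to\cdots\to F_m^*\to E^*\to0$ is exact.

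(3) The graded module $(\bigwedge^rE)^{**}$ is reflexive of rank one, hence isomorphic to $S(-\delta)$ for some $\delta$. Let $\det$ be the natural map to it. Now $E$ is a submodule of a free module $F$ that vanishes in negative degrees. The map $\bigwedge^rE\to\bigwedge^rF$ is nonzero and factors through the double dual, so $\delta\ge0$.
\end{proof}

Finally we record the classical facts that we need about generic matrices.

\begin{thm}\label{generic}
Let $k$ be any field and let $r\ge5$ be odd.
\begin{enumerate}
\item \textup{(See \cite{BV}.)} Let $X$ be a generic $r\times(r-1)$ matrix, and let $D_2$ be the quotient of $k[X]$ by the maximal minors. Then $D_2$ is a Cohen-Macaulay domain of codimension $2$, resolved by the Hilbert-Burch complex. Its singular locus is the locus of rank at most $r-3$, which has codimension $4$ in $\Spec D_2$.
\item \textup{(See \cite{Av,BE,KL}.)} Let $X$ be a generic alternating $r\times r$ matrix, and let $D_3$ be the quotient of $k[X]$ by the Pfaffians of order $r-1$. Then $D_3$ is a factorial Gorenstein domain of codimension $3$, resolved by the Buchsbaum-Eisenbud complex. Its singular locus is the locus of rank at most $r-5$, which has codimension $7$ in $\Spec D_3$.
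\end{enumerate}
\end{thm}

\section{Main Results}\label{mainresults}

We first turn a jump in the maximal shifts of a module into an equation of large degree for a normal domain. In codimension two we use a Bourbaki sequence. Evans and Griffith \cite{EvG} used such sequences to construct normal domains with prescribed local cohomology, and generic versions appear in \cite{SUV}. In codimension three we use the Pfaffian construction of \cite{BE}, in the form for vector bundles studied in \cite{Ok}. In both cases we use only the low-degree elements supplied by Lemma~\ref{syzygy}, and this keeps the degree small.

\begin{thm}\label{transfer}
Let $m\ge2$ and let $M=S/I$ be graded. Suppose that $I$ contains the $\rho$th powers of $\nu$ distinct variables, where $\nu\ge\max\{10,2m+2\}$. Set $a=T_m(M)+\rho$ and assume that $T_{m+1}(M)>2a+1$. Then for $c\in\{2,3\}$ there is a nondegenerate prime $P$ of codimension $c$ in a standard graded polynomial extension $S'$ of $S$ such that
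\begin{enumerate}
\item $S'/P$ is normal and satisfies $(S_m)$ and $(R_3)$;
\item if $c=3$, then $S'/P$ is factorial and satisfies $(R_6)$;
\item $\deg(S'/P)\le\big((\beta_m(M)+4)(a+1)\big)^c$;
\item $T_1(S'/P)\ge T_{m+1}(M)-a$;
\item $\pd(S'/P)\le\dim(S)-m$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $\q$ and $E$ as in Lemma~\ref{syzygy}, adding at most four copies of $S$ so that the rank $r=2s+1$ of $E$ is odd and at least $5$. Then $r\le\beta_m(M)+4$ and $T_0(E)=T_{m+1}(M)$. Let $v_1,\ldots,v_N$ be a basis of the degree $a$ part of $E$.

\smallskip
\emph{The construction.} Suppose $c=2$. Let $S'=S[t_{ij}\mid1\le i\le N,\ 1\le j\le r-1]$ and $E'=E\otimes_SS'$. Put $u_j=\sum_it_{ij}v_i$. Consider
\[L:\quad0\longrightarrow(S')^{r-1}\xrightarrow{\ \varphi\ }E'\xrightarrow{\ \psi\ }S',\]
where $\varphi$ sends the $j$th basis vector to $u_j$, and $\psi(v)=\det(v\wedge u_1\wedge\cdots\wedge u_{r-1})$.

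Suppose $c=3$. Let $S'=S[t_{ij}\mid1\le i<j\le N]$ and $E'=E\otimes_SS'$. Put $\sigma=\sum_{i<j}t_{ij}\,v_i\wedge v_j$. Its $s$th divided power is
\[\sigma^{(s)}=\sum_{i_1<\cdots<i_{2s}}\Pf(t_{i_pi_q})\,v_{i_1}\wedge\cdots\wedge v_{i_{2s}}.\]
Consider
\[L:\quad0\longrightarrow S'\xrightarrow{\ 1\mapsto\psi\ }E^*\otimes_SS'\xrightarrow{\ \varphi\ }E'\xrightarrow{\ \psi\ }S',\]
where $\varphi(\lambda)=\sum_{i<j}t_{ij}\big(\lambda(v_i)v_j-\lambda(v_j)v_i\big)$ and $\psi(v)=\det(v\wedge\sigma^{(s)})$.

In both cases, index $L$ so that $L_0=S'$ and $L_1=E'$. Set $P=\im(\psi)$ and $A=S'/P$. The map $\psi$ is homogeneous and raises degrees by
\[\theta=(r-1)(a+1)-\delta\quad\text{if }c=2,\qquad\theta=s(2a+1)-\delta\quad\text{if }c=3.\]
The ideal $P$ lies in the square of the ideal generated by the $t_{ij}$, so it contains no nonzero linear form.

\smallskip
\emph{Away from $V(\q)$.} Call a nonzero element $g\in S$ \emph{good} if $r$ of the $v_i$ form a basis of $E[g^{-1}]$. By Lemma~\ref{syzygy}(1), every prime of $S$ that does not contain $\q$ avoids some good element.

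Let $g$ be good, and renumber so that the basis is $v_1,\ldots,v_r$. Then $\det(v_1\wedge\cdots\wedge v_r)$ is a unit of $S[g^{-1}]$. Let $\mathbf t$ be the set of variables $t_{ij}$ with $i>r$ if $c=2$, and with $j>r$ if $c=3$. In the chosen basis, the coordinates of the $u_j$, respectively of $\sigma$, have the form
\[X_{ij}=t_{ij}+(\text{an $S[g^{-1}]$-linear combination of }\mathbf t),\qquad t_{ij}\notin\mathbf t.\]
So $S'[g^{-1}]$ is the polynomial ring over $S[g^{-1}]$ in the $X_{ij}$ and $\mathbf t$. Up to signs and a unit, $L[g^{-1}]$ is the Hilbert-Burch complex, respectively the Buchsbaum-Eisenbud complex, of the generic matrix $X$. By Theorem~\ref{generic} it is exact, and
\begin{equation}\label{chart}
A[g^{-1}]\cong S[g^{-1}]\otimes_kD_c[\mathbf t]
\end{equation}
as $S$-algebras. This is a localization of a polynomial ring over $D_c$. It is therefore a Cohen-Macaulay domain, of codimension $c$ in $S'[g^{-1}]$, satisfying $(R_3)$. For $c=3$ it is factorial and satisfies $(R_6)$. Since the terms of $L$ are torsion-free, it also follows that $L$ is a complex.

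\smallskip
\emph{Along $V(\q)$.} Let $\mathfrak P$ be a prime of $S'$ containing $\q$. The ring $S'_{\mathfrak P}$ has depth at least $\nu\ge2m+2$. Up to a free summand, $E'$ is an $(m+1)$st syzygy, so $\depth E'_{\mathfrak P}\ge m+1$. By Lemma~\ref{syzygy}(2), the module $(E^*\otimes_SS')_{\mathfrak P}$ has depth at least $\nu-m\ge m+2$. In both cases, then,
\begin{equation}\label{depths}
\depth(L_i)_{\mathfrak P}\ge m+i\qquad(0\le i\le c).
\end{equation}

The acyclicity lemma \cite[Lemme 1.8]{PS} says that, over a Noetherian local ring, a finite complex of finitely generated modules with $\depth L_i\ge i$ has no homology in positive degrees if that homology has finite length. The homology of our $L$ in positive degrees is supported in $V(\q)$. Localizing at a minimal prime of its support shows that it is zero. So $L$ resolves $A$, and \eqref{depths} and the depth lemma give
\[\depth A_{\mathfrak P}\ge m\qquad\text{whenever }\mathfrak P\supseteq P+\q S'.\]

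As $A$ is Cohen-Macaulay away from $V(\q)$, it satisfies $(S_m)$. No associated prime of $P$ contains $\q$, so all of them have height $c$. A prime of $A$ containing $\q$ therefore has height at least $\nu-c\ge7$. Hence $A$ satisfies $(R_3)$, and $(R_6)$ if $c=3$. By Serre's criterion $A$ is normal. Being graded with $A_0=k$, it has no nontrivial idempotents and is a domain. Thus $P$ is a nondegenerate prime of codimension $c$, and (1) holds.

Moreover, $\pd(E)\le\dim(S)-m-1$ and $\pd(E^*)\le m$. Since $\dim(S)\ge2m+2$, we get $\pd(L_i)+i\le\dim(S)-m$ for all $i$, which proves (5).

\smallskip
\emph{Factoriality.} Let $c=3$ and let $\pi$ be a prime element of $S$. We show that $\pi A$ is prime. Since $(\pi)\not\supseteq\q$, there are good elements $g\notin(\pi)$. For each of them, \eqref{chart} gives
\[(A/\pi A)[g^{-1}]\cong(S/\pi S)[g^{-1}]\otimes_kD_3[\mathbf t].\]
This is a domain, because $D_3$ is a domain over every field. The spectra of these rings cover $U=\Spec(A/\pi A)\setminus V(\q)$. Any two of them meet, since a product of two good elements outside $(\pi)$ is again such an element. So $U$ is an integral scheme. As $A$ is normal and $\pi\ne0$ in $A$, the associated primes of $\pi A$ have height one, and hence lie in $U$. Therefore $\pi A$ is prime.

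A good element $g$ is thus a product of prime elements of $A$, up to a unit, and $A[g^{-1}]$ is factorial. By Nagata's criterion $A$ is factorial. This proves (2).

\smallskip
\emph{The degree and the generators.} The ideal $P'=(\psi(v_1),\ldots,\psi(v_N))\subseteq P$ agrees with $P$ away from $V(\q)$. Since $\nu>c$, it has height $c$. It is nonzero and generated by forms of degree $a+\theta$, so
\[0\le a+\theta\le r(a+1),\]
where the upper bound uses $\delta\ge0$. After extending $k$ to an infinite field, $P'$ contains a regular sequence of $c$ forms of degree $a+\theta$. Hence $\deg(A)\le(a+\theta)^c$, which gives (3).

By exactness, $\psi$ induces an isomorphism $E'/\im(\varphi)\to P$ raising degrees by $\theta$. The module $\im(\varphi)$ is generated in degrees at most $2a+1$; for $c=3$ this follows from Lemma~\ref{syzygy}(2). So a minimal generator of $E'$ of degree $T_{m+1}(M)>2a+1$ remains minimal in the quotient. Its image is a minimal generator of $P$ of degree $T_{m+1}(M)+\theta\ge T_{m+1}(M)-a$. This proves (4).
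\end{proof}

Applying the theorem to the modules of Section~\ref{prelim} gives a two-parameter family.

\begin{thm}\label{family}
For each $m\ge2$ there is a constant $C_1$, depending only on $m$, with the following property. Let $k$ be a field, let $c\in\{2,3\}$, and let $n\ge3$ and $d\ge2$ satisfy $d^{n-1}\ge C_1$. Then there is a nondegenerate prime $P$ of codimension $c$ in a polynomial ring $S'$ over $k$, in at least $2^m(n+1)$ variables, that satisfies \textup{(1)} and \textup{(2)} of Theorem~\ref{transfer} and
\begin{gather*}
\deg(S'/P)\le C_1\big(n^md^{\,2m^2+2m+1}\big)^c,\qquad T_1(S'/P)>d^n,\\
\pd(S'/P)\le2^m(n+1)-m.
\end{gather*}
\end{thm}

\begin{proof}
Take $C_1\ge C_0+4$, and let $M$ be the module of Proposition~\ref{module}. Put $\rho=d+3$ and $\nu=2^mn$. Then $\nu\ge\max\{10,2m+2\}$, and the integer $a=T_m(M)+\rho$ satisfies $a\le(C_0+3)d<d^n$. Hence $T_{m+1}(M)>2d^n>2a+1$, so Theorem~\ref{transfer} applies. It gives $T_1(S'/P)>2d^n-a>d^n$ and the bound on projective dimension. The degree bound follows from Proposition~\ref{module}(2) once $C_1$ is large enough.
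\end{proof}

Letting $d$ grow with $n$ fixed gives counterexamples inside a single projective space. We have not tried to optimize the numbers.

\begin{ex}\label{fixed}
Let $k$ be algebraically closed, take $m=c=2$, and fix $n\ge3$. For large $d$, Theorem~\ref{family} gives a normal domain $A$ with
\[\deg(A)\le C_1n^4d^{26},\qquad T_1(A)>d^n,\qquad\pd(A)\le4n+2.\]
If the ambient ring has more than $4n+4$ variables, then $\depth(A)\ge3$. A general hyperplane section of a normal projective variety of dimension at least two is normal \cite{Se}. So for a general linear form $\ell$, the ring $A/\ell A$ is normal away from the vertex and has depth at least $2$. It is therefore a normal domain. It has the same degree and graded Betti numbers as $A$, over a ring with one variable fewer.

Repeating this step, we obtain nondegenerate projectively normal varieties
\[X_d\subset\PP^{4n+3}\]
of codimension two and degree $O(d^{26})$, whose ideals need a generator of degree greater than $d^n$. For $n=27$ and large $d$, they violate Conjecture~\ref{EGconj} in $\PP^{111}$. More generally, a regularity bound $O(\deg^\lambda)$ for projectively normal varieties in $\PP^{4n+3}$ requires $\lambda\ge n/26$.
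\end{ex}

Letting $n$ grow with $d=2$ gives the result stated in the introduction.

\begin{cor}\label{maincor}
Let $k$ be any field and let $m,c\ge 2$. There is a constant $C$ such that for every large $n$ there is a nondegenerate prime $P$ of codimension $c$ in a polynomial ring $S$ over $k$ with
\[\deg(S/P)\le Cn^{3m} \qquad\text{and}\qquad T_1(S/P)>2^n,\]
for which $S/P$ is normal and satisfies $(S_m)$ and $(R_3)$. If $c=2$, one may take $\deg(S/P)\le Cn^{2m}$. If $c\ge3$, one may take $S/P$ to be factorial and to satisfy $(R_6)$.
\end{cor}

\begin{proof}
For $c\le3$ this is Theorem~\ref{family} with $d=2$. Given a factorial example $A$ of codimension $c\ge3$, adjoin eight variables and set
\[A'=A[p_1,\ldots,p_4,q_1,\ldots,q_4]/(p_1q_1+\cdots+p_4q_4).\]
The map $A\to A'$ is flat, and its fibers are Cohen-Macaulay and satisfy $(R_6)$. So $A'$ satisfies $(S_m)$ and $(R_6)$, and is a normal graded domain. The element $p_1$ is prime in $A'$, because $p_2q_2+p_3q_3+p_4q_4$ is irreducible over every field. Since $A'[p_1^{-1}]$ is a localization of a polynomial ring over $A$, Nagata's criterion shows that $A'$ is factorial. Passing to $A'$ raises the codimension by one, doubles the degree, and keeps the old minimal generators minimal. The result follows by induction on $c$.
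\end{proof}

Since $\reg(S/P)\ge T_1(S/P)-1\ge2^n$, both parts of Question~\ref{normalqst} have a negative answer in every codimension $c\ge2$.

The singularities in these examples cannot be removed altogether. For a smooth complex projective variety of codimension $c$ one has $\reg(S/P)\le c\,(\deg(S/P)-1)$ by \cite{BEL}, and our construction does not decide Conjecture~\ref{EGconj} for smooth varieties. In codimension three over $\mathbb C$, the condition $(R_6)$ is best possible if Hartshorne's conjecture on complete intersections \cite{Ha} holds. Indeed, under $(R_7)$ a general linear section of dimension $7$ would be smooth in $\PP^{10}$. That conjecture would make the section, and hence the variety, a complete intersection.

\end{document}
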